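\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\PP{\mathbb P}
\def\E{\mathcal E}
\def\N{\mathcal N}
\def\M{\mathcal M}
\def\OO{\mathcal O}
\def\p{\partial}
\def\e{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\title[Determination of an anisotropic elastic medium]{Determination of an anisotropic elastic medium from local travel times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the inverse kinematic problem for a three-dimensional elastic body with unrestricted anisotropy. We show that the travel times of the fastest waves, measured near a strictly convex boundary point, determine the $C^\infty$-jets of all 21 density-normalized elastic moduli, and then the moduli themselves near that point. The coefficients need only be smooth. One of the two media compared must satisfy an open and dense condition on its $1$-jet at the point, and no gauge freedom remains. We derive global results for media with a convex foliation and for real-analytic media. Examples show that genericity cannot be omitted.
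\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about the interior of the Earth comes from the arrival times of elastic waves. In an isotropic body the fastest wave follows the geodesics of a conformally Euclidean metric, and the recovery of its speed from boundary travel times is the classical inverse kinematic problem. Rocks and crystals, however, are anisotropic. Their stiffness is described by 21 functions, and the fastest wave, called the qP wave, follows the geodesics of a Finsler metric.

Do the qP travel times between boundary points determine these 21 functions? General Finsler metrics are very far from being determined by their boundary distances \cite{Iv}, so a positive answer has to use the algebraic structure of elasticity. To our knowledge the question has been open for continuously varying media without material symmetry, even for real-analytic ones. We answer it for generic smooth media near a strictly convex boundary point, and globally under further assumptions.

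Our starting point is the scheme by which Lassas, Oksanen and Yang \cite{LOY} recover a spacetime from local time measurements, and whose Riemannian version is in \cite{LSU}. If two geometries first differ in some normal derivative on a hypersurface, then that derivative has a fixed sign along short, nearly tangent geodesics, and the travel times differ. Hence local times determine the whole jet, which is then continued into the manifold.

Two obstacles arise in elasticity. First, a ray sees only one linear combination of 21 unknowns. We show that the combinations seen in any plane of directions, real or complex, span the whole dual space. This follows from a computation of the divisor class group of the slowness surface. Second, smooth coefficients cannot be continued analytically. We use instead the method of Uhlmann and Vasy \cite{UV,V}. Their operator is not elliptic for our problem, and we restore ellipticity by differentiating the data with respect to the angle of incidence.

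\subsection{Previous literature}

For isotropic media the wave speeds were recovered by Rachele \cite{R}, and locally by Stefanov, Uhlmann and Vasy \cite{SUV1}, who treated general Riemannian metrics in \cite{SUV2}. For transversely isotropic media, some of the parameters are recovered under additional assumptions in \cite{MR,HUV,Zou}. Elliptically anisotropic planar media are studied in \cite{ISS}.

With unrestricted anisotropy, uniqueness is known for piecewise constant media from the Dirichlet-to-Neumann map \cite{CNO}, and the qP Finsler metric is determined by travel times from interior sources \cite{HILS}. The closest work is that of de Hoop, Ilmavirta, Lassas and V\'arilly-Alvarado \cite{HILV}. They use algebraic geometry to show that an open piece of the slowness surface determines a generic stiffness tensor, with an application to piecewise constant media. In our problem only the outline of that surface is visible at a boundary point, and nothing is directly visible in the interior.

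Local injectivity of ray transforms with invertible matrix weights is proved in \cite{PSUZ}. Our weight is a single row of length 21. We also use the integral identity of Stefanov and Uhlmann \cite{SU}, the infinitesimal Noether--Lefschetz method \cite{CGGH}, the relation between symmetric determinants and even sets of nodes \cite{Ca}, and B.~Segre's classical idea of rebuilding a surface from its branch curve.

\section{Statement of the results}

We identify a density-normalized stiffness tensor, $c_{ijkl}=c_{jikl}=c_{klij}$, with the form
$$c(p,u)=\sum c_{ijkl}u_ip_ju_kp_l=u\cdot\Gamma_c(p)u,\qquad p,u\in\R^3,$$
where the Christoffel matrix $\Gamma_c(p)$ is symmetric. These forms make up the 21-dimensional space $\E$ of biquadratic forms satisfying $c(p,u)=c(u,p)$. We call $c$ \emph{admissible} if, for all $p\ne0$, the matrix $\Gamma_c(p)$ is positive definite and its largest eigenvalue $\mu(p)$ is simple. This is an open condition. As a maximum of positive definite quadratic forms, $\mu$ has positive definite Hessian. The dual norm is
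$$\phi_c(v)=\max\{p\cdot v:\mu(p)\le1\}.$$
The \emph{mirror image} of $c$ in a plane is $c(Rp,Ru)$, where $R$ is the orthogonal reflection in that plane.

Let $M\subset\R^3$ be a compact connected domain with smooth boundary and inward unit normal $\nu$. A \emph{medium} is a smooth map $c:M\to\E$ with admissible values. Its \emph{rays} are the trajectories of the Hamiltonian $H=\mu(x,p)/2$ with $p\neq0$. The \emph{travel time} $d_c(x,x')$ is the infimum of the $\phi_c$-lengths of curves in $M$ from $x$ to $x'$. The boundary is \emph{strictly convex} at $x_0$ if a boundary defining function, positive inside, has negative second derivative along the rays tangent to $\p M$ at $x_0$.

\begin{theorem}\label{local}
There are proper algebraic subsets $\N\subset\N_\nu\subset\E$, the second depending on a unit vector $\nu$, with the following property. Let $c$ and $\tilde c$ be media for which $\p M$ is strictly convex at $x_0$, and suppose that
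$$d_c(x,x')=d_{\tilde c}(x,x')\quad\text{for all }x,x'\in\p M\text{ near }x_0.$$
\begin{enumerate}
\item[(i)] If $c(x_0)\notin\N$ and $\tilde c(x_0)=c(x_0)$, then $\tilde c=c$ in a neighborhood of $x_0$ in $M$.
\item[(ii)] If $c(x_0)\notin\N_{\nu(x_0)}$, then $\tilde c(x_0)$ is either $c(x_0)$ or its mirror image in $T_{x_0}\p M$. The second case can occur only if the tangential derivative of $c$ at $x_0$ lies in a proper affine subspace determined by $c(x_0)$ and $\p M$.
\end{enumerate}
\end{theorem}

We say that $c$ is \emph{generic at $x_0$} if $c(x_0)\notin\N_{\nu(x_0)}$ and its tangential derivative avoids that subspace. This is an open and dense condition on the $1$-jet of $c$ at $x_0$. Under it, the travel times alone imply $\tilde c=c$ near $x_0$. The medium $\tilde c$ need not be generic or close to $c$.

The \emph{lens data} of $c$ record, for each ray with $\mu=1$ joining two boundary points, the end points, the tangential parts of $p$ at both ends, and the elapsed time.

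\begin{theorem}\label{global}
Let $c$ and $\tilde c$ be media with the same lens data, and let $\p M$ be connected and strictly convex for both. Suppose that $c(x)\notin\N$ for all $x\in M$, and that some smooth function on $M$ has positive second derivative along all rays of $c$. If $c$ is generic at one boundary point, or agrees with $\tilde c$ at one boundary point, then $\tilde c=c$ on $M$.
\end{theorem}

For analytic media no interior geometric condition is needed.

\begin{corollary}\label{analytic}
Let $c$ and $\tilde c$ be as in Theorem \ref{local} and real-analytic in the interior of $M$. If $c$ is generic at $x_0$, then $\tilde c=c$ on $M$.
\end{corollary}

The condition that $c$ avoid $\N$ on all of $M$ is open, but we do not claim that it is dense. Travel times depend only on stiffness divided by density, so the density is not recovered.

\section{Examples}

\subsection{Nearly homogeneous bodies}
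Let $\p M$ be connected with positive Euclidean curvature, and let $c_0\notin\N_{\nu(x_0)}$ be a constant admissible tensor. Every medium $C^1$-close to $c_0$ avoids $\N$, and $|x|^2$ is strictly convex along its rays. Theorem \ref{global} therefore applies to an open dense set of such media.

\subsection{Isotropic media}
If $c=b(x)|p|^2|u|^2+(a(x)-b(x))(p\cdot u)^2$ with $a>b>0$, then $\mu=a|p|^2$ does not depend on $b$. Thus an exceptional set $\N$ is necessary.

\subsection{Layered media}
Let $M=\{x_3\ge0\}$ near the origin, let $c=(1+x_3)c_0$, and let $\tilde c(x)$ be the mirror image of $c(x)$ in the horizontal plane. The boundary is strictly convex for both media. The transformation of curves
$$(y(t),x_3(t))\mapsto\big(y(0)+y(1)-y(1-t),\,x_3(1-t)\big)$$
fixes end points on the boundary and turns $c$-length into $\tilde c$-length. Hence the second case in Theorem \ref{local}(ii) does occur.

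\section{The slowness surface}

In this section tensors are complex unless they are called admissible, and \emph{general} means outside a proper algebraic subset of $\E_\C$. We write $\Gamma=\Gamma_c$ and
$$F(p,m)=\det(m-\Gamma(p)),$$
and denote the adjugate of $m-\Gamma(p)$ by $A$. A vector subscript denotes a directional derivative in $p$, so that $F_\zeta=-\tr(A\,\p_\zeta\Gamma)$.

We give $m$ degree two. Then $\Sigma=\{F=0\}$ is a surface of degree six in the weighted projective space $\PP=\PP(1,1,1,2)$, and it misses the singular point of $\PP$. The sections of $\OO_\Sigma(k)$ are the polynomials of degree $k$ modulo $F$, and $H^1(\OO_\Sigma(k))=0$. A polynomial that has degree at most two in $m$ and is divisible by $F$ is zero.

\begin{proposition}\label{polar}
There is a proper algebraic set $\N$ such that, for $c\notin\N$ and every $\zeta\in\C^3\setminus0$:
\begin{enumerate}
\item[(i)] the polynomial $F_\zeta$ is irreducible, and its divisor on $\Sigma$ is reduced and irreducible;
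\item[(ii)] if $Q\in\E_\C$ and $\tr(A\Gamma_Q)$ vanishes on this divisor, then $Q=0$.
\end{enumerate}
\end{proposition}

We need this for every $\zeta$, so Bertini's theorem does not suffice. We begin by describing $\Sigma$.

For $p\ne0$ the map $c\mapsto\Gamma(p)$ is onto the symmetric matrices. Hence, for general $c$, the map $(p,m)\mapsto m-\Gamma(p)$, $p\ne0$, and its restriction to $m=0$ are transversal to the strata of rank $2,1,0$. These have codimensions $1,3,6$. It follows that the plane sextic $\Sigma\cap\{m=0\}$ is smooth. The singular points of $\Sigma$ are ordinary nodes, at which the rank is one and $m\ne0$. The matrices of rank one form a surface of degree four in $\PP^5$, so there are $4\cdot2^3/2=16$ nodes. We assume these properties from now on. In particular $\Sigma$ is normal and irreducible.

Let $X$ be its minimal resolution, with exceptional curves $E_1,\dots,E_{16}$. By adjunction the canonical class $K$ is the pull-back of $\OO(1)$. The surface $\Sigma$ is the quotient of the sextic $F(p,t^2)=0$ in $\PP^3$ by an involution with fixed points. Thus $\Sigma$ and $X$ are simply connected, and numerical and linear equivalence agree on $X$. We have $K\cdot E_i=0$, $E_i^2=-2$ and
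$$K^2=3,\qquad\chi(\OO_X)=4,\qquad h^{1,1}(X)=10\chi(\OO_X)-K^2=37.$$
Let $\M$ be the cokernel of $m-\Gamma:\OO_\PP(-2)^3\to\OO_\PP^3$. It is a reflexive sheaf of rank one on $\Sigma$, invertible exactly away from the nodes. The sections of $\M(k)$ are represented by vectors of polynomials of degree $k$.

\begin{lemma}\label{syzygy}
Let $S(p)$ be a symmetric matrix of forms of degree $k$ with $\tr(AS)=0$. Then $S=[B,\Gamma]$ for a skew matrix $B$ of forms of degree $k-2$. In particular $S=0$ if $k=1$.
\end{lemma}

\begin{proof}
Expanding in $m$ gives $\tr(S\Gamma^j)=0$ for $j=0,1,2$. Away from finitely many lines in $\C^3$, the eigenspaces of $\Gamma(p)$ are one-dimensional, so its centralizer has the basis $1,\Gamma,\Gamma^2$. There $B\mapsto[B,\Gamma]$ maps the skew matrices bijectively onto the symmetric matrices orthogonal to this basis. The resulting $B(p)$ is holomorphic and homogeneous, and it extends to $\C^3$ by Hartogs' theorem.
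\end{proof}

\begin{lemma}\label{class}
For $c$ outside a countable union of proper analytic subsets, the sheaf of every Weil divisor on $\Sigma$ is $\OO(k)$ or $\M(k)$ for some $k$.
\end{lemma}

\begin{proof}
\emph{Step 1: the classes $K,E_1,\dots,E_{16}$ span $\operatorname{Pic}(X)\otimes\mathbb Q$.}
Outside such a union, every divisor class on $X$ remains of type $(1,1)$ when $c$ varies. It is then orthogonal, in $H^1(\Omega^1_X)$, to all contractions of Kodaira--Spencer classes with holomorphic two-forms, see \cite{CGGH}. Our 17 classes are independent, so it suffices to show that these contractions span at least 20 dimensions.

We restrict them to the smooth part $\Sigma^\circ$ of $\Sigma$ and use
$$0\to T_{\Sigma^\circ}(1)\to T_\PP(1)|_{\Sigma^\circ}\to\OO_{\Sigma^\circ}(7)\to0 .$$
Up to sign, the contraction given by $Q\in\E_\C$ and a linear form $l(p)$ is the image of $l\tr(A\Gamma_Q)$ under the connecting map.

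The products $l(p)Q(p,u)$ span all forms of bidegree $(3,2)$. Indeed, for linear forms $l_1,\dots,l_5$ let $[ij]$ be the product of $l_i(u)l_j(u)$ and the other three forms at $p$. Modulo the span, symbols of disjoint pairs are opposite. Hence
$$[12]=-[34]=[15]=-[23]=[45]=-[12],$$
and $[12]$ lies in the span. By Lemma \ref{syzygy}, the sections $l\tr(A\Gamma_Q)$ therefore span at least $60-9=51$ dimensions.

Sections of $T_\PP(1)$ on $\Sigma^\circ$ extend to $\Sigma$. By the Euler sequence
$$0\to\OO(1)\to\OO(2)^3\oplus\OO(3)\to T_\PP(1)\to0$$
they form a space of dimension $21+13-3=31$. This bounds the kernel of the connecting map, and $51-31=20$.

\emph{Step 2.}
A divisor class on $X$ can now be written $Z=kK-\frac12\sum n_iE_i$ with $k\in\mathbb Q$ and $n_i=Z\cdot E_i$. The class $2kK$ is integral, so $12k^2$ is an integer. So is $3k=K\cdot Z$, and hence so is $k$. Thus, modulo $K$ and the $E_i$, every class equals $\frac12\sum_{i\in I}E_i$, where $I$ is the set of nodes at which its image on $\Sigma$ is not Cartier. The sheaf $\M$ gives the set of all nodes, so the sets $I$ that occur are closed under complement. It is therefore enough to show that $0<|I|<16$ implies $|I|=12$.

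Put $L=K-\frac12\sum_IE_i$. Then $\chi(L)=4-|I|/4>0$. Also $h^2(L)=h^0(\frac12\sum_IE_i)=0$, because an effective divisor orthogonal to $K$ is an integer combination of the $E_i$. So $L$ is effective, and its image $Z$ on $\Sigma$ satisfies $2Z=\operatorname{div}G$ with $\deg G=2$.

Suppose that $G$ depends only on $p$. The triple cover $\Sigma\to\PP^2$ cannot have only even ramification indices over a curve. So $G$ is a square and $Z$ is Cartier, contrary to $I\ne\emptyset$. We may thus take $G=m-q(p)$. Then $F(p,q(p))$ is a square, and
$$F=GG_4-G_3^2,\qquad Z=\{G=G_3=0\},\qquad\deg G_j=j.$$
Where $G_4\ne0$, the divisor $Z$ is cut out by $G_3$. A common zero of $G,G_3,G_4$ is singular on $\Sigma$, hence a node. The three functions are then local coordinates, and $Z$ is a ruling of a quadratic cone, which is not Cartier. By B\'ezout's theorem there are $3\cdot4=12$ such points.
\end{proof}

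\begin{lemma}\label{general}
A general tensor $c$ has the following properties.
\begin{enumerate}
\item[(a)] $F_\zeta$ is an irreducible polynomial for every $\zeta\ne0$.
\item[(b)] There are no $\zeta\ne0$ and plane $\Pi$ such that $u\cdot\p_\zeta\Gamma(p)u=0$ for all $p$ and all $u\in\Pi$.
\item[(c)] If $(Np\cdot\p_p-Nu\cdot\p_u)c=0$ for a matrix $N$, then $N$ is scalar.
\item[(d)] If $c(p,Nu)$ is symmetric in $p,u$ and $N$ is invertible, then $N$ is scalar.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The property is Zariski open, so one example suffices. For $c_0=2\sum_{i<j}p_ip_ju_iu_j$ we have
$$-\tfrac12F_\zeta=mU+2p_1p_2p_3V,\quad U=\sum\zeta_ip_i(p_j^2+p_k^2),\quad V=\sum\zeta_ip_jp_k,$$
with cyclic sums. We compute the greatest common divisor of $U$ and $p_1p_2p_3V$.

If $\zeta=e_i$, it is $p_i$. In all other cases no $p_i$ divides $U$. If $\zeta_3=0\ne\zeta_1\zeta_2$, then
$$V=p_3(\zeta_1p_2+\zeta_2p_1),\qquad U=p_1p_2(\zeta_1p_2+\zeta_2p_1)+p_3^2\,\zeta\cdot p.$$
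So the divisor is $\zeta\cdot p$ when $\zeta_1^2=\zeta_2^2$, and $1$ otherwise. If no $\zeta_i$ vanishes, $V$ is irreducible. An identity $U=lV$ would force $\zeta_1^2=\zeta_2^2=\zeta_3^2$, by the coefficients of $p_i^2p_j$. Normalizing $\zeta_i=\pm1$, we would get $l=\sum\zeta_j\zeta_kp_i$. But then $lV$ contains $p_1p_2p_3$ and $U$ does not.

Thus $F_\zeta$ is irreducible except in nine directions, where it is $\zeta\cdot p$ times an irreducible quartic. Choose $c_1$ so that $q=\tr\Gamma_{c_1}$ is nondegenerate and has none of these directions as an eigenvector. This is possible, since the tensors $q'(p)|u|^2+q'(u)|p|^2$ give every quadratic form as a trace.

Suppose that (a) fails for $c_0+tc_1$ at $\zeta_t\to\zeta\ne0$, along a sequence $t\to0$. Taking limits of normalized factors, we see that $\zeta$ is one of the nine directions and that one factor is linear and tends to $\zeta\cdot p$. This factor divides the coefficient $-t\p_{\zeta_t}q$ of $m^2$. So $\p_\zeta q$ is proportional to $\zeta\cdot p$, a contradiction.

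(b) Regard $c$ as a symmetric bilinear form on $S^2\C^3$, evaluated at $(p^2,u^2)$. The condition says that the three-dimensional spaces $\zeta\C^3$ and $S^2\Pi$ are orthogonal. These are at least six independent linear equations on $c$, while $([\zeta],\Pi)$ has four parameters.

(c) This property is Zariski open, and we test it on $|p|^2|u|^2+(p\cdot u)^2$. Real orthonormal pairs give $Np\cdot p=Nu\cdot u$, so the symmetric part of $N$ is scalar. The equation then says that the skew part vanishes.

(d) The condition says that $L=S^2N$ is self-adjoint for the bilinear form in (b). If the eigenspaces of $L$ have dimension at most $k$, then $\C^6$ is a sum of at most $k$ cyclic subspaces, with generators $z_j$ and dimensions $n_1\ge n_2\ge\cdots$. The form is determined by its values on $(z_i,L^az_j)$ with $i\le j$ and $a<n_j$. There are $\sum jn_j$ of these, which is at most $12$ for $k=3$ and at most $13$ for $k=4$.

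Up to scale, cyclic matrices $N$ have 8 parameters. For them $k\le3$, since a solution of $NZN^T=\lambda Z$ is determined by its value on a cyclic vector of $N^T$. The other nonscalar classes have 5 parameters and are represented by $\operatorname{diag}(1,1,t)$ and a transvection. For them $k\le4$. Both $12+8$ and $13+5$ are less than $21$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{polar}]
(i) Let $c$ satisfy Lemmas \ref{class} and \ref{general}, and suppose that $\operatorname{div}F_\zeta=Z+Z'$ with $Z,Z'$ effective and nonzero. If one of them has a class $\OO(k)$, so has the other. Then $F_\zeta$ factors, contrary to (a).

Otherwise $Z$ and $Z'$ are the divisors of sections of twists of $\M$, given by polynomial vectors $a$ and $b$. On $\Sigma^\circ$ we have locally $A=u\otimes u$, where $u$ spans the kernel of $m-\Gamma$. Hence $F_\zeta=a\cdot Ab$ after scaling. By degrees we may assume that $a$ is constant and $b$ is linear. Lemma \ref{syzygy} gives $\p_\zeta\Gamma=-\frac12(a\otimes b+b\otimes a)$, contrary to (b).

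The set of $c$ for which (i) fails for some $\zeta$ is constructible. We have shown that it has empty interior, so it lies in a proper algebraic set. We let $\N$ contain this set and the proper algebraic sets excluded earlier.

(ii) By (i), $\tr(A\Gamma_Q)=lF_\zeta$ for a linear form $l$. Lemma \ref{syzygy} gives $\Gamma_Q+l\,\p_\zeta\Gamma=[B,\Gamma]$ with $B$ constant and skew. With $Cp=l(p)\zeta$, this reads
$$Q=-(Cp\cdot\p_p+Bu\cdot\p_u)c .$$
As $Q$ and $c$ are symmetric in $p,u$, property (c) shows that $C-B$ is scalar. The symmetric part of $C$ is then scalar and has rank at most two, so it vanishes. Hence $C=0$, $B=0$ and $Q=0$.
\end{proof}

Let $c$ be admissible. The map $p\mapsto v=\frac12\nabla\mu(p)$ is an analytic diffeomorphism of $\R^3\setminus0$. If $u$ is a unit eigenvector for $\mu(p)$, the derivative of $\mu(p)$ in the direction $Q\in\E$ is
$$w(v)Q=Q(p,u)=\tr(A\Gamma_Q)/F_m,\qquad m=\mu(p).$$
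Near a real point, the equation $\zeta\cdot v=0$ is equivalent to $F_\zeta=0$. So for $c\notin\N$, Proposition \ref{polar} gives the following property.
\begin{description}
\item[W] \emph{The weight $w$ is real-analytic. If the holomorphic extension of $wQ$ vanishes on a germ, at a real point $v\ne0$, of a complex plane $\zeta\cdot v=0$, then $Q=0$.}
\end{description}

\begin{proposition}\label{outline}
For each real unit vector $\nu$ there is a proper algebraic set $\N_\nu\supset\N$ such that, for admissible $c\notin\N_\nu$:
\begin{enumerate}
\item[(i)] an admissible $\tilde c$ with $\phi_{\tilde c}=\phi_c$ on $\nu^\perp$ is $c$ or its mirror image in $\nu^\perp$;
\item[(ii)] for some $e\perp\nu$, the function $\mu\mu_{\nu e}/\mu_{\nu\nu}$ on $\{\mu_\nu=0\}$ is not of the form $wQ$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $p=p'+z\nu$ with $p'=(p_1,p_2)\in\nu^\perp$, and put $E=\sum E_i$. By Euler's identity and the smoothness of $\Sigma\cap\{m=0\}$, the polynomials $F_\zeta$ have no common zero on $\Sigma^\circ$. They generate the maximal ideal at each node, since $m\ne0$ there. So they define a system in $|5K-E|$ without base points. The entries of $A$ do the same in $|4K-E|$.

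For $c\notin\N$ and general $\nu$, the following hold. The member $D$ defined by $F_\nu$ is smooth and irreducible. The point $[\nu]$ is not in the image of the curve $\Sigma\cap\{mF_m=0\}$, so $p'\ne0$ on $D$. It lies on no inflectional tangent of $\Sigma\cap\{m=0\}$, and $F_{\nu\nu}\ne0$ at the nodes. These conditions are constructible and invariant under rotations. Hence, for each real $\nu$, they hold outside a proper algebraic set $\N_\nu$.

(i) By duality, $\min_z\mu(p'+z\nu)=\min_z\tilde\mu(p'+z\nu)$. The minimum points for $c$ lie on $D$. Let $\tilde D$ be the irreducible curve containing those for $\tilde c$. Both curves project, by $(p,m)\mapsto(p',m)$, onto the same curve.

The projection of $D$ is birational. Indeed, at a real minimum point $p$ with $\mu(p)=1$, the sextic $z\mapsto F(p+z\nu,1)$ has a double root at $0$. Each of the two smaller eigenvalues gives one positive and one negative root. These four roots are distinct unless the line meets a node, so in general $0$ is the only multiple root.

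Now $K\cdot D=15$, while $\tilde D$ has degree at most $15$ by B\'ezout's theorem. So $\tilde D$ has degree $15$ and projects birationally too, and $D$ is its normalization. The coordinates $\tilde p$ are therefore sections of $K|_D$. The class $D-K=4K-E$ is nef with square $16$, so $H^1(X,K-D)=0$ by the Kawamata--Viehweg theorem. Hence $\tilde p=Tp$ on $D$ for a linear map $T$ such that $T-1$ has range in $\C\nu$. It is invertible, since a plane section has degree three.

The polynomial $F'=\tilde F(Tp,m)$ and its derivative $F'_\nu$ vanish on $D$. By Proposition \ref{polar}(i), $F'=F+lF_\nu$ with $l$ linear, and $F'_\nu\in\C F_\nu$. Thus $lF_{\nu\nu}\in\C F_\nu$, and irreducibility gives $l=0$.

So $\Gamma'(p)=\Gamma_{\tilde c}(Tp)$ has the same characteristic polynomial as $\Gamma(p)$. Its cokernel sheaf $\M'$ is reflexive of rank one, with $h^0(\M')=3$ and $h^0(\M'(-1))=0$. If $c$ satisfies Lemma \ref{class}, this forces $\M'\cong\M$. Comparing presentations gives $\Gamma'=P\Gamma P^{-1}$ with $P$ constant. The statement that every symmetric $\Gamma'$ with this characteristic polynomial is conjugate to $\Gamma$ is constructible in $c$. We may therefore enlarge $\N_\nu$ so that it holds for all $c\notin\N_\nu$.

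By symmetry $P^TP$ commutes with every $\Gamma(p)$, so it is scalar, as $F$ is irreducible. Hence $\tilde c(Tp,u)=c(p,Ou)$ with $O$ complex orthogonal. Since $\tilde c(Tp,Tu)=c(p,OTu)$ is symmetric, Lemma \ref{general}(d) shows that $OT$ is scalar. The map $T$ fixes a plane, and hence a vector of nonzero square. So $T$ is orthogonal and $OT=\pm1$. Thus $T$ is the identity or the reflection in $\nu^\perp$, and $\tilde c(Tp,Tu)=c(p,u)$.

(ii) Suppose that the function equals $wQ_j$ for $e=e_j$, $j=1,2$. Implicit differentiation gives, on $D$,
$$m(F_mF_{\nu j}-F_jF_{\nu m})=F_{\nu\nu}\tr(A\Gamma_{Q_j}).$$
Take a zero of $F_{\nu\nu}$ on $D$. By the choice of $\N_\nu$, it is a smooth point of $\Sigma$ with $m\ne0$. There the gradients of $F$ and $F_\nu$ are independent and have no $\nu$-component. By Euler's identity, their cross product in the variables $(p_1,p_2,m)$ is a nonzero multiple of $(p_1,p_2,2m)$. The displayed equations say that its first two components vanish. This contradicts $p'\ne0$.
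\end{proof}

\section{Proof of the $C^\infty$-jet determination}

Let $c$ and $\tilde c$ be as in Theorem \ref{local}, with $c(x_0)\notin\N$. We use Euclidean boundary normal coordinates $(y,z)$, with $z\ge0$ in $M$, but keep Cartesian components for tensors. By strict convexity, nearby boundary points are joined by short minimizing rays that lie in $z>0$ apart from their ends.

Letting the two points merge shows that $\phi_c=\phi_{\tilde c}$ on $T\p M$ near $x_0$. Legendre duality gives
\begin{equation}\label{variation}
\phi_{c+Q}(v)=\phi_c(v)-\frac{w(v)Q}{2\phi_c(v)}+O(|Q|^2).
\end{equation}
By \textbf{W}, there are 21 tangent vectors at $x_0$ for which the functionals $w(v)$ form a basis of $\E^*$. We apply the inverse function theorem, with the tangent plane as a parameter. It shows that a tensor near $c(x_0)$ is determined, among such tensors, by its norm on any plane near $T_{x_0}\p M$.

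Consequently, if $\tilde c(x_0)=c(x_0)$, then $\tilde c=c$ on $\p M$ near $x_0$. Likewise, if $\tilde c$ is the mirror image of $c$ in the tangent plane at $x_0$, then the same is true at all nearby boundary points.

The next proof is the comparison argument of \cite{LSU,LOY}.

\begin{proposition}\label{jet}
If $\tilde c(x_0)=c(x_0)\notin\N$, then $\tilde c-c$ vanishes to infinite order on $\p M$ near $x_0$.
\end{proposition}

\begin{proof}
Fix a boundary neighborhood on which $\tilde c=c\notin\N$, the travel times agree and the boundary is strictly convex. Suppose that there $\tilde c-c=z^kQ(y)+O(z^{k+1})$ with $k\ge1$, and that $Q(y_0)\ne0$ for some $y_0$. By \textbf{W} there is a tangent vector $v_0$ at $y_0$ with $w(v_0)Q(y_0)\ne0$. By \eqref{variation}, $\phi_{\tilde c}-\phi_c$ has a strict and constant sign for $z>0$ and $(y,z,v)$ near $(y_0,0,v_0)$.

Let $y_1\in\p M$ approach $y_0$ from the direction $v_0$. The minimizing rays of both media from $y_0$ to $y_1$ then lie in that neighborhood. If the sign is negative, the $c$-ray shows that $d_{\tilde c}(y_0,y_1)<d_c(y_0,y_1)$. If it is positive, the $\tilde c$-ray gives the opposite inequality. Hence $Q=0$, and we conclude by induction on $k$.
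\end{proof}

\begin{proof}[Proof of Theorem \ref{local}(ii)]
The first assertion is Proposition \ref{outline}(i). Suppose that the mirror case holds.

Let $y(t)$ be a unit speed geodesic of the common Finsler metric on $\p M$, with $y(0)=x_0$. Along it put
$$P=\p_{\dot z}\phi_c,\qquad J=\p_z\phi_c-\dot P.$$
Write nearby curves as graphs $q=(n,z)$ over this geodesic. At $q=0$ the Euler--Lagrange expression of the length is $(0,J)$. Let $G$ be the Hessian of the length element in $\dot q$ at $x_0$, which is positive definite. The minimizing ray from $y(0)$ to $y(t)$ satisfies $G\ddot q=(0,J(0))+O(t)$. Inserting it into the length gives
$$d_c(y(0),y(t))=t-\tfrac1{24}(G^{-1})_{zz}J(0)^2t^3+O(t^4),$$
and strict convexity means that $J(0)<0$.

The reflection preserves $(G^{-1})_{zz}$ and changes the sign of $P$. Hence $J(0)=\tilde J(0)$, that is, $2\dot P=\p_z\phi_c-\p_z\phi_{\tilde c}$ on $T_{x_0}\p M$. The level surfaces of $z$ have parallel tangent planes along the normal line. So, by \eqref{variation}, the right side has the form $wQ$. Thus
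\begin{equation}\label{mirror}
\dot P\in\{wQ:Q\in\E\}
\end{equation}
as a function on the unit tangent vectors at $x_0$.

As a function on $T^*\p M$, $P$ is defined by $\mu_\nu(y,p'+P\nu)=0$. Its derivative $\dot P$ is its Poisson bracket with the Hamiltonian of the boundary metric. So $\dot P$ is affine in the tangential derivative of $c$, and \eqref{mirror} defines an affine subspace.

Now multiply $c$ by $1+e\cdot(x-x_0)$, where $e\perp\nu$. This leaves the function $P$ unchanged and adds
$$-\tfrac12\mu\,e\cdot\p_{p'}P=\mu\mu_{\nu e}/(2\mu_{\nu\nu})$$
to $\dot P$ at $x_0$. By Proposition \ref{outline}(ii), the subspace is proper. The failure of \eqref{mirror} is an open condition, since $Q\mapsto wQ$ is injective on tangent directions.
\end{proof}

\section{Local determination of the medium}

We first prove a local uniqueness result for ray transforms. Write $x=(r,y)\in\R\times\R^2$ and $v=(\lambda,\omega)$, where $\omega=(\cos\theta,\sin\theta)$. For $(x,\lambda)$ near zero, consider a smooth family of curves
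$$\gamma_{x,v}(t)=x+tv+t^2(\alpha,\beta)(x,v,t),\qquad|t|\le T,\qquad\alpha>0.$$

\begin{proposition}\label{ray}
Let $W_0$ and $W_1$ be smooth matrix functions of $(x,v,t)$ such that $w=W_1(0,\cdot,0)$ has property \textbf{W} at the points $(0,\omega)$. Let $f$ be a smooth vector function near the origin, supported in $\{r\le-\delta_0|y|^2\}$ for some $\delta_0>0$. If
\begin{equation}\label{integral}
\int_{-T}^T\big(W_1\nabla f(\gamma_{x,v}(t))+W_0f(\gamma_{x,v}(t))\big)\,dt=0
\end{equation}
for all $(x,\lambda)$ near zero and all $\theta$, then $f=0$ near the origin.
\end{proposition}

\begin{proof}
For small $(x,\lambda)$ the curves meet the support of $f$ only at small $|t|$. We may therefore decrease $T$, and cut off the weights in $x$ and $t$, without affecting \eqref{integral}.

Let $W$ be either weight, let $\psi\in C_0^\infty(\R\times S^1)$, and let $\e>0$ be small. As in \cite{V}, put $\lambda=\e s$, $t=\e\tau$ and
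$$R=s\tau+\alpha\tau^2,\qquad Y=\tau\omega+\e\tau^2\beta .$$
We define
$$A_\psi g(x)=\int\psi(s,\theta)e^{-R}\,W\,g(r+\e^2R,y+\e Y)\,d\tau\,ds\,d\theta .$$
Then $A_\psi=\operatorname{Op}(a_\psi)=a_\psi(x,\e^2D_r,\e D_y)$, where
$$a_\psi(x,\xi,\eta)=\int\psi\,e^{(i\xi-1)R+i\eta\cdot Y}\,W\,d\tau\,ds\,d\theta .$$
Let $\Lambda=(1+\xi^2+|\eta|^2)^{1/2}$ and
$$M_k=\Lambda^{-1}\big(\e^2+(1+\xi^2)\Lambda^{-2}\big)^{k/2}.$$
We write $a\in S(M_k)$ if each derivative of $a$ is $O(M_k)$, uniformly in small $\e$. Both $\Lambda$ and $(\e^2\Lambda^2+1+\xi^2)^{1/2}$ are at least one and have bounded derivatives of positive order. So $M_k^{\pm1}$ are order functions, uniformly in $\e$.

\emph{Step 1: we have $a_\psi\in S(M_0)$, and $a_\psi\in S(M_k)$ if $\psi=\chi^{(k)}(s)\vartheta(\theta)$ with $\chi\in C_0^\infty(\R)$.}

The factor $e^{-R}$ has Gaussian decay in $\tau$, which settles bounded $(\xi,\eta)$. The map $(s,\theta,\tau)\mapsto(R,Y)$ has Jacobian $\pm\tau^2(1+O(T))$, and its derivatives grow polynomially in $\tau$. By integration by parts, the region $|\tau|\ge1/2$ contributes $O(\Lambda^{-\infty})$ with all derivatives. We may thus insert a cutoff $\chi_0(\tau)$ supported in $|\tau|\le1$.

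The real phase is $\tau\Phi$, where $\Phi=\xi(s+\alpha\tau)+\eta\cdot(\omega+\e\tau\beta)$. On a cone $|\xi|\ge\delta|\eta|$ we use $\Phi/\xi$ as a variable in place of $s$. Stationary phase then gives a symbol of order $-1$. At $x=0$ and $\e=0$ its leading term is
\begin{equation}\label{cone}
\frac{2\pi}{|\xi|}\int\psi(-\eta\cdot\omega/\xi,\theta)\,W(0,(0,\omega),0)\,d\theta .
\end{equation}
On this cone $M_k$ is comparable to $M_0$.

It remains to treat the region where $\sigma=(\xi+i)/|\eta|$ is small. Put $\kappa=\xi/|\eta|$ and $\hat\eta=\eta/|\eta|$. For independent real parameters $\lambda,b,s$, with $\lambda$ and $b$ small, let
$$I(\lambda,b,s)=\int\vartheta\chi_0\,e^{i|\eta|\tau(b+\kappa\alpha\tau+\hat\eta\cdot(\omega+\e\tau\beta))}e^{-s\tau-\alpha\tau^2}W\,d\tau\,d\theta .$$
The critical points of the phase are $\tau=0$, $\theta=\theta_b$, where $\theta_b$ is either solution of $\hat\eta\cdot\omega=-b$. They are nondegenerate, and the critical value is identically zero. Hence $I$ is a symbol of order $-1$ in $|\eta|$, smooth in all the other parameters, and
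\begin{equation}\label{stationary}
|\eta|I=\frac{2\pi}{\sqrt{1-b^2}}\sum_{\theta_b}\vartheta(\theta_b)\,W(x,(\lambda,\omega(\theta_b)),0)+O(|\eta|^{-1}),
\end{equation}
with all derivatives in the parameters. The same argument, with $\psi$ in place of $\vartheta$, gives $a_\psi\in S(M_0)$.

Differentiation under the integral sign gives $\p_sI=i|\eta|^{-1}\p_bI$. For $\psi=\chi^{(k)}\vartheta$ we therefore have, modulo $O(\Lambda^{-\infty})$,
\begin{equation}\label{gain}
\begin{split}
a_\psi&=\int\chi^{(k)}(s)\,I(\e s,\kappa s,s)\,ds\\
&=(-1)^k\int\chi(s)\big((\e\p_\lambda+\sigma\p_b)^kI\big)(\e s,\kappa s,s)\,ds .
\end{split}
\end{equation}
All derivatives of $\sigma$ are $O(|\sigma|)$. In this region $M_k$ is comparable to $|\eta|^{-1}(\e^2+|\sigma|^2)^{k/2}$, so Step 1 follows.

\emph{Step 2: for $W=W_1$ there are finitely many pairs $(\psi_j,k_j)$, as in Step 1, such that}
\begin{equation}\label{elliptic}
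\sum_j|M_{k_j}^{-1}a_{\psi_j}Q|\ge|Q|/C
\end{equation}
\emph{for all vectors $Q$, all $(\xi,\eta)$, and all small $x$ and $\e$.}

Consider first small $\sigma$, and take $\int\chi=1$. Let $(\hat\e,\hat\sigma)$ be the unit vector in $\R\times\C$ in the direction of $(\e,\sigma)$. Choose $\vartheta$ equal to one near one solution $\theta_0$ of $\hat\eta\cdot\omega=0$, and to zero near the other. By \eqref{stationary} and \eqref{gain}, as $(x,\e,\sigma)\to0$,
$$M_k^{-1}a_\psi=2\pi(-1)^k\frac{d^k}{ds^k}\Big|_{s=0}\frac{w(\hat\e s,\omega(\theta_{\hat\sigma s}))}{\sqrt{1-\hat\sigma^2s^2}}+o(1).$$
The directions $(\hat\e s,\omega(\theta_{\hat\sigma s}))$ sweep out a germ of the plane $\zeta\cdot v=0$ with $\zeta=(\hat\sigma,\hat\e\hat\eta)$. By \textbf{W}, the derivatives of all orders have no common kernel. The parameters $(\hat\e,\hat\sigma,\hat\eta)$ and $Q/|Q|$ range over a compact set. Hence finitely many $k$ and $\vartheta$ give \eqref{elliptic} for $|\sigma|\le\sigma_0$, with some $\sigma_0>0$.

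Elsewhere we take $k=0$. By \textbf{W}, the matrices $w(0,\omega)$, $\omega\in S^1$, have no common kernel. Large frequencies with $|\sigma|\ge\sigma_0$ lie in a cone $|\xi|\ge\delta|\eta|$. There the matrices \eqref{cone} have no common kernel as $\psi$ varies. At a fixed frequency and $x=\e=0$, we have $a_\psi=\int\psi\,\mathcal G\,w(0,\omega)\,ds\,d\theta$, where the Gaussian integral
$$\mathcal G=\int e^{(i\xi-1)(s\tau+\alpha\tau^2)+i\tau\eta\cdot\omega}\,d\tau$$
never vanishes. Again there is no common kernel. Compactness, first for the directions in the cone and then for the remaining bounded frequencies, proves \eqref{elliptic}.

\emph{Step 3.}
After replacing $\xi$ by $\e\xi$, our quantization is the standard one with semiclassical parameter $\e$. The composition and $L^2$ theorems \cite[Chapter 4]{Z} give
$$\operatorname{Op}(M_{k_j}^{-1})A_{\psi_j}=\operatorname{Op}(M_{k_j}^{-1}a_{\psi_j})+O_{L^2\to L^2}(\e),$$
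and these operators are uniformly bounded for both weights. For $W=W_1$, the bound \eqref{elliptic} and G\aa rding's inequality yield
\begin{equation}\label{garding}
\|g\|\le C\sum_j\|\operatorname{Op}(M_{k_j}^{-1})A_{\psi_j}g\|
\end{equation}
for small $\e$ and all $g$ supported in a fixed ball about the origin.

Let $f_1$ be $f$ times a function of $r$ equal to one for $r\ge-2\delta$ and to zero for $r\le-3\delta$. For small $\delta$, the support of $f_1$ lies in that ball. Denoting the weight by a superscript, consider
$$A^{1}_{\psi}(e^{r/\e^2}\nabla f_1)+A^{0}_{\psi}(e^{r/\e^2}f_1).$$
This is $\e^{-1}e^{r/\e^2}$ times an average of the integrals \eqref{integral} for $f_1$. It vanishes for $r\ge-\delta$, because the curves involved stay in $r\ge-\delta-O(\e^2)$. Hence each of its Sobolev norms is $O(\e^{-N}e^{-\delta/\e^2})$ for some $N$. As $M_k^{-1}\le\Lambda^{k+1}$, the estimate \eqref{garding} gives
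$$\|e^{r/\e^2}\nabla f_1\|\le C\|e^{r/\e^2}f_1\|+C\e^{-N}e^{-\delta/\e^2}.$$
Integration by parts gives $\|e^{r/\e^2}f_1\|\le\e^2\|e^{r/\e^2}\p_rf_1\|$, so the first term on the right can be absorbed. Letting $\e\to0$, we obtain $f=0$ for $r>-\delta$.
\end{proof}

Let $\Phi_t$ and $\tilde\Phi_t$ denote the Hamiltonian flows of two media.

\begin{lemma}\label{continuation}
Let $c$ and $\tilde c$ be media near $x_0\in\R^3$, with $c(x_0)\notin\N$, that agree where $h\ge0$. Here $h(x_0)=0$, $dh(x_0)\ne0$, and $h$ has positive second derivative along the rays tangent to $\{h=0\}$ at $x_0$. Suppose that, for small $T>0$,
\begin{equation}\label{flows}
\tilde\Phi_{2T}\circ\Phi_{-T}=\Phi_T
\end{equation}
near the covectors of these rays at $x_0$. Then $\tilde c=c$ near $x_0$.
\end{lemma}

\begin{proof}
Choose coordinates centered at $x_0$ with $r=h-\delta_0|y|^2$. For small $\delta_0$, the rays $\gamma_{x,v}$ of $c$ and the difference $f=\tilde c-c$ satisfy the geometric assumptions of Proposition \ref{ray}. By Taylor's formula, $\tilde H-H=L(x,p)f(x)$ near $x_0$, where $L$ is smooth and $L(x_0,p)=w(v)/2$.

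Let $V$ and $\tilde V$ be the Hamiltonian vector fields. By \eqref{flows}, the map $\tilde\Phi_{-t}\circ\Phi_t$ is the same at $t=\pm T$. Differentiating in $t$, as in \cite{SU}, we get
$$\int_{-T}^T\big(D\tilde\Phi_{-t}\,(V-\tilde V)\big)(\Phi_t(x,p))\,dt=0 .$$
The momentum component of this identity has the form \eqref{integral}, with
$$W_1(0,v,0)\nabla f=\tfrac12\big(w(v)\p_jf\big)_{j=1}^3 .$$
This weight has property \textbf{W}, and Proposition \ref{ray} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}(i)]
Extend $c$ smoothly across $\p M$, and put $\tilde c=c$ outside $M$. By Proposition \ref{jet}, this extension is smooth near $x_0$.

A nearly tangent ray of $c$ near $x_0$ meets $M$ in at most one short chord. The tangential derivatives of $d_c$ give the tangential parts of $p$ at the ends of the chord. The normal parts are then determined by $\mu=1$ and the sense of crossing. So the chord of $\tilde c$ with the same ends has the same end covectors and the same duration. This proves \eqref{flows}, and Lemma \ref{continuation} applies with $h=-z$.
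\end{proof}

\section{Global determination of the medium}

\begin{proof}[Proof of Theorem \ref{global}]
The minimizing $c$-ray between two nearby boundary points has a counterpart for $\tilde c$ with the same ends and duration, and conversely. Hence $d_c=d_{\tilde c}$ near the diagonal of $\p M\times\p M$. By Theorem \ref{local}, the set of boundary points where $\tilde c=c$ is nonempty and open. It is also closed, so it is all of $\p M$. By the same theorem, the support $Z$ of $\tilde c-c$ does not meet $\p M$.

Suppose that $Z\ne\emptyset$. Let $h$ be the convex function, normalized so that its maximum on $Z$ is $h(x_0)=0$. If $dh(x_0)=0$, then $x_0$ is a strict local minimum of $h$. It is then isolated in $Z$, which is impossible for the support of a continuous function. So $dh(x_0)\ne0$.

Fix a small $T>0$. Consider a $c$-ray that at time zero is close to $x_0$ and nearly tangent to $\{h=0\}$. By convexity, it stays in $\{h>0\}$ for $|t|\ge T$ and reaches $\p M$ in both directions. The $\tilde c$-ray with the same entry covector agrees with it up to time $-T$. By the equality of the lens data it has the same exit covector and exit time, so it also agrees with it from time $T$ on. Thus \eqref{flows} holds. Lemma \ref{continuation} gives $x_0\notin Z$, a contradiction.
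\end{proof}

\begin{proof}[Proof of Corollary \ref{analytic}]
By Theorem \ref{local}, the analytic function $\tilde c-c$ vanishes on an open subset of the connected interior of $M$. Hence it vanishes identically.
\end{proof}

\end{document}
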